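\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\A{\mathcal A}
\def\LL{\mathcal L}
\def\g{\gamma}
\def\e{\varepsilon}
\def\vr{\varrho}
\def\dd{\,\mathrm d}
\def\ee{\bm e}
\def\Var{\operatorname{Var}}

\begin{document}

\title[Non-uniqueness for the Landau equation]{The Landau equation with very soft potentials: Non-uniqueness of finite entropy solutions in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that uniqueness fails for the spatially homogeneous Landau equation (one species, power law kernel, no forcing) when the exponent $\g$ is sufficiently negative and the dimension $d$ is large in terms of $|\g|$. For a dense set of initial data with finite mass, energy and entropy, we construct two distinct local solutions. Both are smooth for $t>0$, attain the datum strongly, conserve mass, momentum and energy, and satisfy the entropy identity. As $\g\to-\infty$, the integrability of the data can be taken to approach the critical one. The solutions come from the two ways in which an infinite chain of Maxwellians can merge in pairs.
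\end{abstract}

\maketitle

\section{Introduction}
We consider the Cauchy problem for the spatially homogeneous Landau equation in $\R^d$,
\begin{equation}\label{eq:L}
\partial_tf=\nabla_v\cdot\int_{\R^d}|v-v_*|^{\g+2}\,\Pi(v-v_*)\big\{f_*\nabla f-f\nabla f_*\big\}\dd v_*,\qquad f(0)=f_{\rm in},
\end{equation}
where $f=f(t,v)\ge0$, $f_*=f(t,v_*)$ and $\Pi(z)=\mathrm{Id}-z\otimes z/|z|^2$.

For moderately soft potentials, $-2\le\g<0$, Alonso, Bagland and Lods \cite{ABL} derive $L^p$ and pointwise bounds for \eqref{eq:L} from the physical estimates and moments. They point out that for very soft potentials, $-d\le\g<-2$, the uniqueness of weak solutions is an open problem. We show that in part of this range the answer is negative, even among solutions which are classical at all positive times.

\subsection{Notations}
We write $\langle v\rangle=\sqrt{1+|v|^2}$, $L^1_2=L^1(\langle v\rangle^2\dd v)$ and $z=v-v_*$. A unit vector $\ee\in\R^d$ is fixed. For a matrix, $\|\cdot\|$ is the operator norm and $|\cdot|$ is the Hilbert--Schmidt norm. The entropy and its dissipation are
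$$
H(f)=\int f\log f\dd v,\qquad D(f)=2\iint|z|^{\g+2}\big|\Pi(z)(\nabla-\nabla_*)\sqrt{ff_*}\big|^2\dd v\dd v_*.
$$

\begin{defi}\label{def:weak}
A weak solution of \eqref{eq:L} on $[0,T]$ is a nonnegative $f\in C([0,T];\mathcal D'(\R^d))$, bounded in $L^1_2\cap L\log L$, with $f(0)=f_{\rm in}$ and the following properties.
\begin{enumerate}
\item Mass, momentum and energy are conserved, and $H(f(t))+\int_0^tD(f(s))\dd s\le H(f_{\rm in})$.
\item The function $ff_*|z|^{\g+2}$ is integrable on $[0,T]\times\R^{2d}$, and for $\varphi\in C^1([0,T];C_c^\infty(\R^d))$,
$$
\Big[\int f\varphi\Big]_0^t=\int_0^t\!\!\int f\partial_s\varphi+\int_0^t\!\!\iint ff_*|z|^{\g}\Big\{|z|^2\Pi(z):D^2\varphi-(d-1)z\cdot(\nabla\varphi-\nabla\varphi_*)\Big\}.
$$
\end{enumerate}
\end{defi}
\noindent
Such a solution is in particular an $H$-solution in the sense of Villani \cite{Vi}. Throughout the paper,
$$\g=-2k.$$

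\subsection{The role of the dimension}
We first describe the mechanism informally. Suppose that $f$ is a sum of clusters with masses $m_i$, means $x_i$ and total variances $\theta_i$. In large dimension, the squared distance between typical particles of two clusters $i$ and $l$ is close to its average
$$\Delta_{il}=|x_i-x_l|^2+\theta_i+\theta_l.$$
Collisions within a cluster change neither its mean nor its variance. After a linear change of time, one therefore expects the closed \emph{cluster system}
\begin{equation}\label{eq:ODE}
\dot x_i=\sum_{l\ne i}m_l\Delta_{il}^{-k}(x_l-x_i),\qquad
\dot\theta_i=\sum_{l\ne i}m_l\Delta_{il}^{-k}\big(|x_l-x_i|^2+\theta_l-\theta_i\big).
\end{equation}
In this system clusters attract each other. For large $k$, the closest pair merges first.

Now place clusters $n\le0$ on a half-line, with gaps which grow geometrically, but slowly, with $n$. If $n$ and $n+1$ merge, then $n+1$ is pulled away from $n+2$. The nearest neighbour of $n+2$ is then $n+3$, and these two merge next. So the parity of the pairing is transmitted along the chain. The chain has no first element, and nothing selects the parity. Truncating it at an even or at an odd index leads to two different limits.

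\subsection{Main results}
Let $p_c=d/(d+\g+2)$ be the critical Lebesgue exponent; see \cite{ABDL}. It equals $3/2$ for the Coulomb potential in dimension three.

\begin{theo}\label{theo:main}
Let $\kappa\in(0,1)$. There is $\g_\kappa<-2$ such that, for every $\g\le\g_\kappa$, there is $d_0>|\g|$ with the following property. Let $d\ge d_0$ and define $p\in(1,p_c)$ by
$$1-\frac1p=\kappa\Big(1-\frac1{p_c}\Big).$$
Let $h_0$ be any nonnegative Schwartz function. Then every neighbourhood of $h_0$ in $L^1_2\cap L^p$ contains a positive datum $f_{\rm in}$, smooth outside the origin, for which \eqref{eq:L} has two weak solutions $f^{\rm even}$ and $f^{\rm odd}$ on some interval $[0,T]$ with
$$f^{\rm even}(t_n)\ne f^{\rm odd}(t_n)\qquad\text{along a sequence }t_n\downarrow0.$$
Each of the two solutions satisfies:
\begin{enumerate}
\item $f\in C([0,T];L^1_2\cap L^p)$;
\item $f$ is a positive smooth solution on $(0,T]\times\R^d$, and $f(t)$ is a Schwartz function for $t>0$;
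\item $H(f(t))+\int_0^tD(f(s))\dd s=H(f_{\rm in})$ for all $t\in[0,T]$;
\item $\sup_v\int|v-v_*|^\g f(t,v_*)\dd v_*\le C/t$.
\end{enumerate}
\end{theo}

Thus the data with more than one solution are dense in the nonnegative cone of $L^1_2\cap L^p$. In particular they occur arbitrarily close to equilibrium. The uniqueness criterion of Fournier and Gu\'erin \cite{FG}, proved for $d=3$, asks that the quantity in (4) be integrable in time. Our solutions miss this condition by at most a logarithm.

The theorem has definite limits. The thresholds $|\g_\kappa|$ and $d_0$ are large, and the solutions are constructed only on a finite time interval. We cover neither $d=3$ nor the Coulomb exponent $\g=-d$.

The proof has three steps.
\begin{itemize}
\item We prove that \eqref{eq:ODE} transmits the parity, also in the presence of small errors.
\item We bound the singular moments $\int f|v-c|^{-m}\dd v$ in a scale invariant way, uniformly in $d$. Collisions increase such a moment only through a term of order $1/d$, while a nearby cluster decreases it by heating.
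\item From this bound we deduce that each cluster concentrates, so that \eqref{eq:ODE} holds up to small errors. An induction shows that one fixed dimension suffices for all the mergers.
\end{itemize}

\subsection{Related literature}
Uniqueness has mostly been studied for $d=3$. For hard potentials see \cite{DV}, and for moderately soft potentials see \cite{FG,Wu}. For very soft potentials, weak solutions are provided by \cite{Vi,De}. Guillen and Silvestre \cite{GS} proved that smooth solutions do not blow up. Solutions which become smooth instantly exist for weighted $L^1$ data of finite entropy \cite{DGGL,Ji}.

The uniqueness theorems in the very soft range need more than the physical bounds. We mention the criteria of \cite{FG,Fo,CG}, the Prodi--Serrin conditions of \cite{ABDL}, the results in critical spaces \cite{HJL,GSu}, and the weak-strong principle of \cite{Ta}. The problem below the critical exponent is described as open in \cite{GGN}.

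On the negative side, Gismondi, Golding and Novack \cite{GGN} construct rough stationary solutions of the isotropic Landau model, in a generalized sense, by Nash iteration. Non-uniqueness of renormalized solutions of the inhomogeneous hard sphere Boltzmann equation is obtained in \cite{OA}. We know of no earlier example of non-uniqueness for \eqref{eq:L} in the class of Definition \ref{def:weak}.

The idea of obtaining two solutions from an even and an odd pattern in an infinite cascade is not ours. It is used by Palasek \cite{Pa} for a dyadic model, and by Coiculescu and Palasek \cite{CP} for the Navier--Stokes equations. Infinite sequences of collisions also produce non-uniqueness for sticky particles \cite{BN}. Our concentration estimate is a weighted form of the Bakry--\'Emery argument \cite{BGL}, and identity \eqref{eq:pov} is of Povzner type.

\subsection{Organization of the paper}
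Section \ref{sec:ode} treats the cluster system. Section \ref{sec:mom} introduces the approximate solutions and bounds their singular moments. Section \ref{sec:red} reduces their evolution to the cluster system, and Section \ref{sec:lim} completes the proof of Theorem \ref{theo:main}. The two appendices collect standard facts on parabolic equations and Gaussian measures.

\section{The cluster system}\label{sec:ode}

\subsection{Choice of the parameters}
The parameters are chosen in the following order: a large absolute constant $\lambda$, any $\mu\ge2$, a large $k$, and finally a large $d$. We set
$$
q=(\mu\lambda)^{\frac1{2k}},\qquad \beta=\frac{2k\log\mu}{\log(\mu\lambda)},\qquad\nu=2k-\beta,\qquad\text{so that}\quad q^\beta=\mu,\quad q^\nu=\lambda,
$$
and
$$
\delta=\frac1{1000k},\qquad\tau=\frac{20}{k\mu},\qquad\eta=\frac1{4(1+\mu)}.
$$
We always take $k$ so large that $q\le1.01$, $\nu\ge4$ and $1/k\le\eta/4$. Cluster $i\in\Z$ has mass $m_i=\mu^i$. It starts with mean $r_i\ee$ and variance $\delta q^{2i}$, where
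$$r_i=\frac{q^i}{q-1},\qquad r_{i+1}-r_i=q^i.$$
Its position along the chain, and a measure of its distance from a point mass at $r_i\ee$, are
$$\xi_i=x_i\cdot\ee,\qquad\omega_i=q^{-i}|x_i-r_i\ee|+q^{-2i}\theta_i.$$

\subsection{One merger}
In the next statement the clusters $i<0$ are already out of the way, and $(0,1)$ is the next pair.

\begin{prop}\label{prop:ode}
There is an absolute constant $\lambda\ge4$ such that the following holds for $\mu\ge2$ and $k\ge k_0(\mu)$. Let $J_1\ge2$, $t_0\in\{0,\tau\lambda^{-2}\}$ and $\bar t\in[t_0,\tau]$. Let $(x_i,\theta_i)\in C^1([t_0,\bar t];\R^d\times(0,\infty))$ be indexed by a finite interval of $\Z$ containing $0,1,2$. Assume that:
\begin{itemize}
\item for $i\le J_1$, both equations in \eqref{eq:ODE} hold up to errors of size at most $\lambda^{-J_1}$;
\item for $i>J_1$, one has $\omega_i\le2\delta$ on $[t_0,\bar t]$;
\item at time $t_0$,
\begin{equation}\label{eq:H}
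\xi_i\le r_{-1}-\eta\quad(i<0),\qquad\omega_i\le(2+2^{-i})\delta\quad(i\ge0).
\end{equation}
\end{itemize}
Then $\omega_i\le(2+2^{2-i})\delta$ on $[t_0,\bar t]$ for $i\ge2$. If $\bar t=\tau$, then moreover
\begin{equation}\label{eq:out}
\omega_0(\tau/\lambda)\le1/k,\qquad\xi_i(\tau)\le r_1-\eta q^2\quad(i\le1).
\end{equation}
\end{prop}

\begin{proof}
In this proof $C$ denotes absolute constants, independent of $\lambda$. We work on the maximal interval starting at $t_0$ on which
\begin{equation}\label{eq:boot}
\xi_i\le r_{-1}-\frac\eta2\quad(i<0),\qquad r_0-\frac1k\le\xi_0,\xi_1\le r_1+\frac1k,\qquad\omega_i\le\frac1k\quad(i\ge2).
\end{equation}
We shall see that these inequalities stay strict, so that this interval is $[t_0,\bar t]$.

\smallskip\noindent
\emph{Step 1: weak interactions.} Cluster $l$ contributes at most $\mu^l|\xi_l-\xi_i|^{1-2k}$ to $|\dot x_i|$, and at most $\mu^l|\xi_l-\xi_i|^{2-2k}$ to $|\dot\theta_i|$. If $l\ge2$ and $i<l$, then $\xi_l-\xi_i\ge(1-3/k)q^{l-1}$ by \eqref{eq:boot}. Also $(1-3/k)^{-2k}\le C$ and $q^{2k}=\mu\lambda$. For $i\ge2$ and $j=1,2$ we get
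$$
\sum_{l\ne i}\mu^l|\xi_l-\xi_i|^{j-2k}\le C\lambda^{1-i}q^{j(i-1)}+C\mu\sum_{l>i}(q^j/\lambda)^{l-1}\le C\mu\lambda^{1-i}q^{ji}.
$$
For $2\le i\le J_1$, the variation of $\omega_i$ is therefore at most $C\mu\lambda^{1-i}\tau$. This is less than $3\cdot2^{-i}\delta$ if $\lambda$ is large. The assertion on $\omega_i$ follows.

In the same way, the clusters $l\ge2$ contribute at most $C\mu/\lambda$ to the equations of any $i\le1$. The distance between the groups $\{i<0\}$ and $\{0,1\}$ is at least $q^{-1}+\eta/2-1/k$, which exceeds $1+\eta/4$ for large $k$. Each group thus contributes at most $2\mu(1+\eta/4)^{2-2k}$ to the equations of the other, and this is less than $\mu/\lambda$ for large $k$. In summary, each of the two groups solves its own system \eqref{eq:ODE} up to errors bounded by
$$\mathsf F=C\mu/\lambda.$$
We take $\lambda$ so large that $\mathsf F\tau\le\delta$.

In the group $\{i<0\}$, the internal terms in $\dot\xi_i$ are nonpositive at any index where $\xi_i$ is maximal. Hence
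\begin{equation}\label{eq:old}
\max_{i<0}\xi_i\le r_{-1}-\eta+\delta.
\end{equation}

\noindent
\emph{Step 2: position of the pair.} Set
$$
M=1+\mu,\quad X=x_1-x_0,\quad\Delta=\Delta_{01},\quad w=\Delta^{-k},\quad\zeta(t)=\exp\Big(-M\int_{t_0}^tw\Big)\in(0,1].
$$
At time $t_0$ we have $|x_i-r_i\ee|+\theta_i\le3\delta$ for $i=0,1$. Since $|\dot X+MwX|\le2\mathsf F$, we get $|X-\zeta\ee|\le8\delta$. The barycentre $(x_0+\mu x_1)/M$ stays within $4\delta$ of $(r_1-1/M)\ee$. Consequently
\begin{equation}\label{eq:pair}
\Big|x_0-\Big(r_0+\frac{\mu(1-\zeta)}M\Big)\ee\Big|\le12\delta,\qquad\Big|x_1-\Big(r_1-\frac{1-\zeta}M\Big)\ee\Big|\le12\delta.
\end{equation}
All the inequalities in \eqref{eq:boot} are now seen to be strict.

\smallskip\noindent
\emph{Step 3: the time of the merger.} Assume $\bar t=\tau$. The difference $\vartheta=\theta_0-\theta_1$ satisfies
$$\dot\vartheta\ge w\big((\mu-1)|X|^2-M\vartheta\big)-2\mathsf F,$$
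so $\vartheta\ge-5\delta$. It follows that
$$
\dot\Delta\le-Mw|X|^2-(\mu-1)w\vartheta+8\mathsf F\le-Mw\big(|X|^2-5\delta\big)+8\mathsf F.
$$
Initially $\Delta\le1+19\delta$. As long as $\zeta\ge1/2$, we have $|X|^2-5\delta\ge0.24$, hence $\Delta\le1+27\delta$ and $w\ge0.97$. For large $\lambda$ this gives $\dot\Delta\le-Mw/5$, that is,
$$\frac{\mathrm d}{\mathrm dt}\Delta^{k+1}\le-\frac{(k+1)M}5.$$
Since $\Delta(t_0)^{k+1}\le2$, this lasts for a time at most $\tau/2$. So $\zeta(\tau)\le1/2$, and the second part of \eqref{eq:out} follows from \eqref{eq:old} and \eqref{eq:pair}.

As long as $\zeta\ge1-\delta$, we have $\Delta\ge(1-9\delta)^2$. Then $w\le2$, $|\dot\zeta|\le2M$ and $|\dot\theta_0|\le2\mu+\mathsf F$. For large $\lambda$ we have $2M\tau/\lambda<\delta$, so this regime lasts beyond the time $\tau/\lambda$. At that time $\theta_0\le5\delta$ and, by \eqref{eq:pair}, $|x_0-r_0\ee|\le13\delta$. This proves the first part of \eqref{eq:out}.
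\end{proof}

From now on $\lambda,\mu,k$ are fixed as in Proposition \ref{prop:ode}.

\section{Bounds on the singular moments}\label{sec:mom}

In Sections \ref{sec:mom} and \ref{sec:red}, constants and lower bounds on $d$ depend only on $\mu$, $k$ and any parameters indicated. \emph{The constants do not depend on $d$}, nor on the objects $N,n,h$ introduced below.

\subsection{The approximate solutions}
Let $G_i$ be $\mu^i$ times the Gaussian density with mean $r_i\ee$ and covariance $\delta q^{2i}d^{-1}\mathrm{Id}$. Let $h\ge0$ be a Schwartz function such that
\begin{equation}\label{eq:h}
\sup_c\int h(v)\big(|v-c|^{2-2k}+|v-c|^{-4k}\big)\dd v\le\frac1d.
\end{equation}
For an integer $N\ge3$, set $\e=q^{-2N}/d$, $\alpha(z)=(|z|^2+\e)^{-k}$ and $a_0(z)=|z|^2\Pi(z)$. Let $f=f^N$ be a nonnegative Schwartz solution on $[0,1]$ of
\begin{equation}\label{eq:app}
\partial_tf=\nabla\cdot(\A\nabla f-\bm bf),\qquad f(0)=h+\sum_{i=-N}^0G_i,
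\end{equation}
where
$$
\A=\frac{(\alpha a_0)*f}{2(d-1)},\qquad\bm b=\nabla\cdot\A=-\frac12(\alpha z)*f.
$$
Such a solution exists by Appendix \ref{app:par}. For $\e=0$, the equation is \eqref{eq:L} with time multiplied by $2(d-1)$.

We regard \eqref{eq:app} as a linear equation with the coefficients $\A,\bm b$. Its solutions with data $G_i$ are denoted by $f_i$ and called \emph{clusters}. Together with the solution with datum $h$, they add up to $f$. The dual operator is
$$\LL\varphi=\A:D^2\varphi+2\bm b\cdot\nabla\varphi.$$
In terms of the singular moments $P_m(t,c)=\int f(t,v)|v-c|^{-m}\dd v$, we have
\begin{equation}\label{eq:coef}
|\LL\varphi|\le P_{2k-2}\|D^2\varphi\|+P_{2k-1}|\nabla\varphi|,\qquad0\le\A\le\frac{P_{2k-2}}d\,\mathrm{Id}.
\end{equation}

Fix $c\in\R^d$ and write $y=|v-c|^2$, $y_*=|v_*-c|^2$. Note that $|z|^2-2z\cdot(v-c)=y_*-y$. Computing $\LL\psi(y)$ and exchanging $v$ and $v_*$ in the term with $\psi'$ gives
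\begin{equation}\label{eq:pov}
\begin{split}
\frac{\mathrm d}{\mathrm dt}\int f\psi(y)={}&-\iint_{y_*>y}\alpha ff_*\big(\psi'(y_*)-\psi'(y)\big)(y_*-y)\\
&+\frac2{d-1}\iint\alpha ff_*\,\psi''(y)\,|(v-c)\wedge z|^2,
\end{split}
\end{equation}
where $|(v-c)\wedge z|^2\le y\min(y_*,|z|^2)$.

\subsection{A scale invariant estimate}
A \emph{stage} is an integer $n\equiv N \pmod 2$ with $-N\le n\le-2$. Its time interval is
$$I_{-N}=[0,\tau\lambda^{-N}],\qquad I_n=[\tau\lambda^{n-2},\tau\lambda^n]\quad(n>-N).$$
These intervals cover $[0,\tau\lambda^{-3}]$. Define
$$R(t)=(t+\lambda^{-N})^{1/\nu},\qquad\vr(t,v)=\min\big(1,\max(R(t),|v|)\big).$$
On $I_n$ we have $C^{-1}q^n\le R\le2q^n$ and $\sqrt\e\le R\le\vr\le1$.

\begin{prop}\label{prop:mom}
Let $d$ be large and let $\bar t$ belong to one of the intervals $I_n$. Assume that for every stage $n$,
\begin{equation}\label{eq:heat}
\int_{B(r_{n+2}\ee,\,q^{n+2})}f(t,v)\dd v\ge\frac12\mu^{n+2}\qquad\text{for }t\in I_n\cap[0,\bar t].
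\end{equation}
Then
\begin{equation}\label{eq:P}
P_m(t,c)\le C\vr(t,c)^{\beta-m}\qquad\text{for }t\le\bar t,\quad c\in\R^d,\quad2k-2\le m\le4k.
\end{equation}
\end{prop}

\begin{proof}
Put $Y(t,c,L)=\int f(t,v)(|v-c|^2+L^2)^{1-k}\dd v$.

\smallskip\noindent
\emph{Step 1: the initial time.} Let $0<L\le1$. By \eqref{eq:h} and Lemma \ref{lem:gauss},
$$
Y(0,c,L)\le1+\sum_{q^i\le L}q^{i\beta}L^{2-2k}+C\sum_{q^i>L}q^{i(2-\nu)}\le K_0L^{2-\nu}.
$$
Next let $\vr=\vr(0,c)$. The clusters with $r_i\ge\vr/2$ contribute at most $C\sum q^{i(\beta-4k)}\le C\vr^{\beta-4k}$ to $P_{4k}(0,c)$. If $r_i<\vr/2$ for some $i\ge-N$, then $\vr>R(0)$, so $|c|\ge\vr$ and $|c-r_i\ee|\ge\vr/2$. By Lemma \ref{lem:gauss}, such clusters contribute at most $C\vr^{-4k}\sum q^{i\beta}\le C\vr^{\beta-4k}$. Thus
$$P_{4k}(0,c)\le K_1\vr(0,c)^{\beta-4k}.$$

Let $K>2K_1$ be a constant to be fixed below. We work on the maximal time interval on which, for all $c$ and all $L\in[R(t),1]$,
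\begin{equation}\label{eq:boot2}
Y(t,c,L)\le3K_0L^{2-\nu},\qquad P_{4k}(t,c)\le K\vr(t,c)^{\beta-4k}.
\end{equation}
Splitting the integral at $|v-c|=\vr$ shows that, on this interval,
\begin{equation}\label{eq:PK}
P_m\le\vr^{4k-m}P_{4k}+2^{k-1}\vr^{2k-2-m}Y(t,c,\vr)\le C_K\vr^{\beta-m}\qquad(2k-2\le m\le4k).
\end{equation}
The best constants in \eqref{eq:boot2} are continuous in time. It therefore suffices to improve both of them. Only the constants denoted by $C_K$ depend on $K$.

\smallskip\noindent
\emph{Step 2: the bound on $Y$.} Use \eqref{eq:pov} with the convex function $\psi(y)=(y+L^2)^{1-k}$. The first term is nonpositive, and $y\psi''\le k^2L^{-2}\psi$. By \eqref{eq:PK},
$$\partial_tY\le C_Kd^{-1}L^{-2}R^{2-\nu}Y.$$
Since $\int_0^tR^{2-\nu}\le\frac\nu2R(t)^2$, we obtain $Y(t,c,L)\le e^{C_K/d}K_0L^{2-\nu}$ for $L\ge R(t)$. This improves the first bound when $d$ is large in terms of $K$.

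\smallskip\noindent
\emph{Step 3: a differential inequality for $P_{4k}$.} Use \eqref{eq:pov} with $\psi(y)=y^{-j}$ and $j=2k$. This is justified by approximation, since $f$ is a Schwartz function and $d>4k+2$. If $y_*\ge2y$, then
$$\big(\psi'(y_*)-\psi'(y)\big)(y_*-y)\ge\tfrac j4\,y^{-j-1}y_*.$$
For large $d$, half of this absorbs the second term of \eqref{eq:pov} on the region $y_*\ge2y$. What remains of that term is at most
$$\frac Cd\iint\alpha ff_*\,y^{-j-1}\min(2y,|z|^2).$$
Let $\vr=\vr(t,c)$. Where $y\le\vr^2/4$, we have $\vr(t,v)\ge\vr/2$, and we use $P_{2k}(t,v)\le C_K\vr^{-\nu}$. Where $y>\vr^2/4$, we use $y^{-1}P_{2k-2}(t,v)\le C_K\vr^{-2}R^{2-\nu}$. Since $\vr^{-\nu}\le\vr^{-2}R^{2-\nu}$, we find
\begin{equation}\label{eq:dP}
\partial_tP_{4k}\le\frac{C_K}d\,\vr^{-2}R^{2-\nu}P_{4k}-\frac j8\iint_{y_*\ge2y}\alpha ff_*\,y^{-j-1}y_*.
\end{equation}
As long as $R(t)\le|c|$, the number $\vr(t,c)$ is constant in time. As in Step 2, we then get $P_{4k}\le2K_1\vr^{\beta-4k}$ for large $d$.

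\smallskip\noindent
\emph{Step 4: heating.} Suppose now that $|c|\le R(t)$, so that $\vr=R$. If $v_*$ lies in the ball in \eqref{eq:heat}, then $2R\le|v_*-c|\le CR$, because $r_{n+2}\ge100q^{n+2}$. If also $y\le R^2$, then $y_*\ge2y$ and $\alpha\ge C^{-1}R^{-2k}$. The ball carries a mass at least $C^{-1}R^\beta$. So the quantity subtracted in \eqref{eq:dP} is at least
$$c_0R^{2-\nu}\int_{y\le R^2}fy^{-j-1},$$
where $c_0\in(0,1)$ is independent of $K$. For $\iota\in(0,1)$, splitting at $y=\iota^2R^2$ and using the bound on $Y(t,c,R)$ gives
$$P_{4k}\le\iota^2R^2\int_{y\le R^2}fy^{-j-1}+C_\iota R^{\beta-4k}.$$
Hence $W=R^{4k-\beta}P_{4k}$ satisfies
$$R^\nu\dot W\le\Big(\frac{4k-\beta}\nu+\frac{C_K}d-\frac{c_0}{\iota^2}\Big)W+\frac{c_0C_\iota}{\iota^2}.$$
Choose $\iota$ such that $c_0\iota^{-2}=2+(4k-\beta)/\nu$. For $d\ge C_K$ we get $R^\nu\dot W\le-W+K_2$, with $K_2$ independent of $K$. By Steps 1 and 3, $W\le2K_1$ at the first time at which $R\ge|c|$. Therefore $W\le\max(2K_1,K_2)$ afterwards. The choice $K=2\max(2K_1,K_2)$ improves the second bound in \eqref{eq:boot2}, and \eqref{eq:PK} gives \eqref{eq:P}.
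\end{proof}

\section{Reduction to the cluster system}\label{sec:red}

\subsection{Normalization of a stage}\label{sec:norm}
The transformation
\begin{equation}\label{eq:scal}
f^{[n]}(t,v)=\mu^{-n}q^{nd}f(\lambda^nt,q^nv)
\end{equation}
preserves the equation, with $\e$ replaced by $q^{-2n}\e$, and sends $G_{n+i}$ to $G_i$. If $n$ is a stage, it also preserves \eqref{eq:h}, and $q^{-2n}\e\le1/d$. It maps $I_n$ to $[t_0,\tau]$, where $t_0=0$ if $n=-N$ and $t_0=\tau\lambda^{-2}$ otherwise.

We fix a stage $n$, apply \eqref{eq:scal} and shift the indices of the clusters by $n$, keeping the same notation. Only indices of existing clusters are considered; they include $0,1,2$. Until the end of Section \ref{sec:err}, we assume that \eqref{eq:heat} holds up to the normalized time $\bar t\in[t_0,\tau]$.

Put $\chi(v)=(|v|/\langle v\rangle)^\nu$. For $2k-2\le m\le4k$, Proposition \ref{prop:mom} gives
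\begin{equation}\label{eq:Pn}
P_m(t,v)\le C\big(t+\chi(v)\big)^{\frac{\beta-m}\nu}\quad\text{on }(0,\bar t],\qquad P_m\le C\quad\text{on }[t_0,\bar t].
\end{equation}
For $m=2k$, $2k-1$, $2k-2$, the exponent is $-1$, $-1+\frac1\nu$, $-1+\frac2\nu$ respectively. By \eqref{eq:coef}, $|\LL\langle v\rangle^m|\le C_mt^{-1+1/\nu}\langle v\rangle^m$ for every real $m$. So any nonnegative Schwartz solution $g$ of the linear equation satisfies
\begin{equation}\label{eq:wt}
\int g(t)\langle v\rangle^m\dd v\le C_m\int g(0)\langle v\rangle^m\dd v,\qquad t\le\bar t.
\end{equation}
We apply this to $g_J=f-\sum_{|l|\le J}f_l$. Using \eqref{eq:h} and Lemma \ref{lem:gauss}, we obtain
\begin{equation}\label{eq:rem}
\int g_J(t)\langle v\rangle^{2-2k}\dd v\le C\Big(\frac1d+\sum_{l<-J}\mu^l+\sum_{l>J}\mu^lr_l^{2-2k}\Big)\le C\Big(\frac1d+2^{-J}\Big).
\end{equation}

At each time, let $V_i$ be independent random vectors with densities $\bar f_i=\mu^{-i}f_i$, and put
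$$x_i=\E V_i,\qquad\theta_i=\E|V_i-x_i|^2.$$
By \eqref{eq:wt}, $\E\langle V_i\rangle^2\le C(1+q^{2i})$. Testing the equation of $f_i$ gives
\begin{equation}\label{eq:exact}
\dot x_i=-\iint\alpha z\,\bar f_if_*,\qquad\dot\theta_i=\iint\alpha\big(|z|^2-2z\cdot(v-x_i)\big)\bar f_if_*.
\end{equation}
For $i\ge0$ it follows that $|\dot x_i|+q^{-i}|\dot\theta_i|\le Ct^{-1+1/\nu}$, so $\omega_i\le\delta+Cq^{-i}$. We fix $J_1\ge2$, depending only on $\mu$ and $k$, such that
\begin{equation}\label{eq:far}
\omega_i\le2\delta\quad\text{on }[0,\bar t]\qquad\text{for all }i>J_1.
\end{equation}

\subsection{Concentration of the clusters}
\begin{lem}\label{lem:conc}
For large $d$, every $1$-Lipschitz function $\varphi$ satisfies $\Var\varphi(V_i)\le C_i/d$ at all times $t\le\bar t$.
\end{lem}

\begin{proof}
By approximation, we may assume that $\varphi$ is smooth and bounded with all its derivatives. Let $u$ solve $(\partial_s+\LL)u=0$ on $[0,t]$ with $u(t)=\varphi$.

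\smallskip\noindent
\emph{Step 1: a Bochner inequality.} Write $\mathsf p=\nabla u(v)$, $\mathsf S=D^2u(v)$ and $\mathsf B=(\mathsf p\cdot\nabla_z)(\alpha a_0)$. Differentiating the equation gives
$$
(\partial_s+\LL)|\nabla u|^2=\int f_*\Big\{\frac{\alpha|z|^2|\Pi\mathsf S|^2-\mathsf B:\mathsf S}{d-1}+2\,\mathsf p\cdot\nabla_z(\alpha z)\,\mathsf p\Big\}\dd v_*.
$$
Here
$$\mathsf B=(\mathsf p\cdot\nabla\alpha)a_0+\alpha\big(2(\mathsf p\cdot z)\mathrm{Id}-\mathsf p\otimes z-z\otimes\mathsf p\big).$$
Since $|z||\nabla\alpha|\le2k\alpha$, we have $|\mathsf B|\le\sqrt d\,(2k+4)\alpha|z||\mathsf p|$. Moreover $\mathsf Bz\cdot z=0$, so the diagonal entry of $\mathsf S$ in the direction $z$ does not contribute to $\mathsf B:\mathsf S$. Therefore
$$
\mathsf B:\mathsf S\le\sqrt2\,|\mathsf B|\,|\Pi\mathsf S|\le\alpha|z|^2|\Pi\mathsf S|^2+\tfrac d2(2k+4)^2\alpha|\mathsf p|^2.
$$
Also $\|\nabla(\alpha z)\|\le(2k+1)\alpha$. By \eqref{eq:Pn},
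\begin{equation}\label{eq:boch}
(\partial_s+\LL)|\nabla u|^2\ge-CP_{2k}|\nabla u|^2\ge-\frac{C_1}{s+\chi}|\nabla u|^2.
\end{equation}

\noindent
\emph{Step 2: a barrier.} We have $|\nabla\chi|\le C\chi^{1-1/\nu}$ and $\|D^2\chi\|\le C\chi^{1-2/\nu}$. By \eqref{eq:coef} and \eqref{eq:Pn},
$$|\LL\chi|\le C_2,\qquad\A\nabla\chi\cdot\nabla\chi\le C_2\chi/d.$$
Set $A=2C_2+1$, $\ell=C_1A$ and
$$\Psi(s,v)=\Big(\frac{A+1}{As+\chi(v)}\Big)^\ell.$$
Then $\Psi\ge1$ for $s\le1$. If $d\ge\ell+1$,
\begin{equation}\label{eq:bar}
(\partial_s+\LL)\Psi\le\frac{\ell\,\Psi}{As+\chi}\Big(-A+C_2+\frac{(\ell+1)C_2}d\Big)\le-\frac{C_1}{s+\chi}\Psi.
\end{equation}
The maximum principle on $[s_0,t]$, for any $s_0>0$, gives $|\nabla u|^2\le\Psi$. By continuity this also holds at $s=0$, $v\ne0$.

The computation \eqref{eq:bar} also shows that $(\partial_s+\LL)\Psi(s+s_0,v)\le0$. Integrating against $\bar f_i$ and letting $s_0\to0$, we get
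$$
\int|\nabla u(s)|^2\bar f_i(s)\le\int\Psi(s)\bar f_i(s)\le C\int\big(1+|v|^{-\nu\ell}\big)\bar f_i(0)\le C_i.
$$
The last inequality is Lemma \ref{lem:gauss}, for $d\ge2\nu\ell+4$.

\smallskip\noindent
\emph{Step 3: the variance.} The integral $\int u\bar f_i$ is constant in $s$, and $(\partial_s+\LL)u^2=2\A\nabla u\cdot\nabla u$. Hence
$$
\Var_{\bar f_i(t)}\varphi=\Var_{\bar f_i(0)}u(0)+2\int_0^t\!\!\int\A\nabla u\cdot\nabla u\,\bar f_i\dd v\dd s.
$$
The first term is at most $C_i/d$ by the Gaussian Poincar\'e inequality. So is the second, because $\|\A\|\le Cd^{-1}s^{-1+2/\nu}$.
\end{proof}

\subsection{The error terms}\label{sec:err}
\begin{prop}\label{prop:red}
Let $J\ge J_1$ be large enough, and let $d$ be large enough in terms of $J$. Then, on $[t_0,\bar t]$ and for $-J\le i\le J_1$, the equations \eqref{eq:ODE}, with the sums restricted to $|l|\le J$, hold up to errors of size at most $\lambda^{-J_1}$.
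\end{prop}

\begin{proof}
In \eqref{eq:exact}, decompose the factor $f_*$ according to $f=g_J+\sum_{|l|\le J}f_l$.

\smallskip\noindent
\emph{The term $l=i$} vanishes. Indeed, $z$ and $|z|^2-2z\cdot(v-x_i)=|v_*-x_i|^2-|v-x_i|^2$ are antisymmetric in $(v,v_*)$.

\smallskip\noindent
\emph{The remainder.} For $m\in\{2k-2,2k-1\}$, let $U_m(v)=\int g_J(v_*)|z|^{-m}\dd v_*$. By \eqref{eq:Pn}, $U_m\le C$ everywhere. For $|v|\le L$, split the integral at $|z|=\iota$ and use \eqref{eq:Pn} and \eqref{eq:rem}. This gives
$$U_m(v)\le C\iota^{4k-m}+C_{\iota,L}\big(d^{-1}+2^{-J}\big).$$
For every $i\le J_1$ we have $\E\langle V_i\rangle^2\le Cq^{2J_1}$, so $|V_i|>L$ with probability at most $CL^{-2}$. Choosing $L$, then $\iota$, then $J$ and $d$, we can make $\E\,U_m(V_i)^2$ as small as we wish, uniformly in $i\le J_1$. By the Cauchy--Schwarz inequality, the contribution of $g_J$ to \eqref{eq:exact} is then at most $\lambda^{-J_1}/2$.

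\smallskip\noindent
\emph{The terms $l\ne i$.} Now $J$ is fixed and $d\to\infty$. All the convergences below are uniform in the other data. Let $Z=V_i-V_l$ and $\Delta=\Delta_{il}=\E|Z|^2\le C_J$. By \eqref{eq:Pn}, $\E|Z|^{-4k}\le C_J$, so $\Delta\ge C_J^{-1}$ by Jensen's inequality. Lemma \ref{lem:conc} and the tensorization of the variance give
$$\E\big(|Z|-\sqrt\Delta\big)^2\le2\Var|Z|\le C_J/d.$$
Since $\e\le1/d$, it follows that $\alpha(Z)|Z|^j-\Delta^{j/2-k}\to0$ in probability for $j=1,2$. These variables are bounded in $L^{4k/(2k-j)}$, and this exponent exceeds $2$. So they converge in $L^2$. In particular
$$\E\big|\alpha(Z)Z-\Delta^{-k}Z\big|^2\to0,\qquad\E\,\alpha(Z)|Z|^2-\Delta^{1-k}\to0.$$
We may therefore replace $\alpha$ by $\Delta^{-k}$ in the contribution of $f_l$, with an error which tends to zero. Finally,
$$-\E Z=x_l-x_i,\qquad\E\big(|Z|^2-2Z\cdot(V_i-x_i)\big)=|x_l-x_i|^2+\theta_l-\theta_i,$$
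which are the expressions in \eqref{eq:ODE}.
\end{proof}

\subsection{Transmission of the parity}
We return to the original variables of \eqref{eq:app}. The parity is detected by the mass in the sets
$$\Omega_n=\big\{v:\ |v\cdot\ee-r_n|\le\tfrac12\eta q^n,\quad|v-r_n\ee|\le q^n\big\}.$$

\begin{prop}\label{prop:par}
There is $d_0=d_0(\mu,k)>4k+2$ such that the following holds for $d\ge d_0$, $N\ge3$ and $h$ satisfying \eqref{eq:h}.
\begin{enumerate}
\item The bounds \eqref{eq:P} hold on $[0,\tau\lambda^{-3}]$.
\item If $n$ is a stage, $t\in I_n$ and $n+2\le i\le0$, then $\int_{B(r_i\ee,q^i)}f^N(t)\ge\mu^i/2$.
\item For $-N\le n\le-2$,
\begin{equation}\label{eq:obs}
\mu^{-n}\int_{\Omega_n}f^N(\tau\lambda^{n-1},v)\dd v\quad
\begin{cases}\ \ge3/4&\text{if }n\equiv N\pmod 2,\\ \ \le1/4&\text{otherwise.}\end{cases}
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Take $J$, and then $d$, so large that Proposition \ref{prop:red} applies and that \eqref{eq:rem} implies $\int_{\Omega_1}g_J\le1/8$. We prove by induction on the stage $n$ that:
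\begin{itemize}
\item \eqref{eq:heat} holds during all the earlier stages;
\item in the normalized variables of stage $n$, \eqref{eq:H} holds at time $t_0$ for all $i\ge-J$.
\end{itemize}
At the first stage there is no cluster $i<0$, and $\omega_i(0)=\delta$. So the claim holds.

Assume it for the stage $n$, and use the normalized variables. By Markov's inequality,
\begin{equation}\label{eq:mark}
\mathbb P\big(|V_i-r_i\ee|\ge q^i\big)\le\omega_i+\omega_i^2.
\end{equation}
Let $\bar t\le\tau$ be maximal such that $\omega_2\le1/10$ on $[t_0,\bar t]$. By \eqref{eq:mark}, condition \eqref{eq:heat} holds up to $\bar t$. By \eqref{eq:far} and Proposition \ref{prop:red}, we may apply Proposition \ref{prop:ode} to the clusters $|i|\le J$. It gives $\omega_2(\bar t)\le3\delta$, so $\bar t=\tau$. Using \eqref{eq:far} for $i>J$, we conclude that
$$
\omega_i\le(2+2^{2-i})\delta\ \text{ on }[t_0,\tau]\quad(i\ge2),\qquad\xi_i(\tau)\le q^2(r_{-1}-\eta)\quad(-J\le i\le1).
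$$
Passing to the stage $n+2$ divides lengths by $q^2$ and lowers the indices by $2$. These bounds then give \eqref{eq:H} for that stage, and the induction is complete. Assertions (1) and (2) follow from Proposition \ref{prop:mom} and \eqref{eq:mark}.

For (3), it suffices to show that in the normalized variables of every stage,
$$\int_{\Omega_0}f(\tau/\lambda)\ge\frac34,\qquad\int_{\Omega_1}f(\tau)\le\frac14.$$
At time $\tau/\lambda$ we have $\omega_0\le1/k\le\eta/4$ by \eqref{eq:out}. By \eqref{eq:mark}, Lemma \ref{lem:conc} and Chebyshev's inequality, $V_0\notin\Omega_0$ with probability at most $2/k+C/d$. This is less than $1/4$ for large $d$.

At time $\tau$, every $\xi_i$ with $|i|\le J$ is at distance at least $\eta/2$ from the interval $[r_1-\eta q/2,r_1+\eta q/2]$. By Lemma \ref{lem:conc}, these clusters put a mass at most $C_J/d$ in $\Omega_1$. The remainder $g_J$ adds at most $1/8$. This proves the second inequality for large $d$.
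\end{proof}

\section{Construction of the two solutions}\label{sec:lim}

We now fix $d\ge d_0$ and $h$. Constants may depend on them, but not on $N$. Put $T=\tau\lambda^{-3}$.

\subsection{Pointwise bounds}
\begin{lem}\label{lem:pt}
On $[0,T]\times\R^d$ and for every $m\ge0$,
\begin{equation}\label{eq:pt}
\A\ge C^{-1}\vr^{2-\nu}\langle v\rangle^{-2k}\,\mathrm{Id},\qquad f^N\le C_m\vr^{\beta-d}\langle v\rangle^{-m}.
\end{equation}
\end{lem}

\begin{proof}
Let $t\in I_n$ and $\vr=\vr(t,v)$. Choose $i\in[n+2,0]$ such that $q^i$ is comparable to $\vr$, and let $B=B(r_i\ee,q^i)$. On the doubled ball we have $\vr(t,\cdot)\ge q^i$. By \eqref{eq:P} with $m=4k$, a ball of radius $2\iota q^i$ centred there has mass at most $C\iota^{4k}\mu^i$. The points of $B$ within distance $\iota q^i$ of a given line are covered by $C/\iota$ such balls. For a fixed small $\iota$, these points carry a mass at most $\mu^i/4$. By Proposition \ref{prop:par}(2), the rest of $B$ carries at least $\mu^i/4$.

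For a unit vector $\sigma$, the number $a_0(z)\sigma\cdot\sigma$ is the squared distance from $v_*$ to the line $v+\R\sigma$. For $v_*\in B$ we have $\alpha\ge C^{-1}(\vr\langle v\rangle)^{-2k}$. This proves the first bound.

For the second, consider the cylinder
$$Q=\big((t-\tfrac12\vr^\nu,t]\cap[0,T]\big)\times B(v,\tfrac12\vr).$$
The function $\vr(\cdot,\cdot)$ is comparable to $\vr$ on $Q$. By \eqref{eq:P}, $\|\A\|\le C\vr^{2-\nu}$ and $|\bm b|\le C\vr^{1-\nu}$ there. After rescaling $Q$ to unit size, \eqref{eq:moser} thus applies with $\Lambda=C\langle v\rangle^{2k}$.

The mass of $f^N$ on each time slice of $Q$ is at most $C_m\vr^\beta\langle v\rangle^{-m}$. For $|v|\le2$ this follows from \eqref{eq:P}. For $|v|>2$ it follows from \eqref{eq:wt}, whose proof applies equally in the original variables. Finally, summing the bounds $G_i(w)\le C_mq^{i(\beta-d)}(1+q^{-i}|w|)^{-m}$ with $m>d$ gives
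$$f^N(0,w)\le C_m\vr(0,w)^{\beta-d}\langle w\rangle^{-m}.$$
Since $m$ is arbitrary, the factor $\Lambda^C$ in \eqref{eq:moser} is harmless, and the second bound follows.
\end{proof}

\subsection{Proof of Theorem \ref{theo:main}}
Choose $\mu\ge2$ such that $\log\mu\ge\kappa\log(\mu\lambda)$, and set $\g_\kappa=-2k_0(\mu)$. Let $\g=-2k\le\g_\kappa$ and $d\ge d_0(\mu,k)$. Then
\begin{equation}\label{eq:p}
d\big(1-1/p\big)=\kappa(2k-2)<\beta,\qquad\text{so that}\quad|v|^{\beta-d}\in L^p_{\rm loc}.
\end{equation}

\noindent
\emph{Step 1: compactness.} Let $h$ satisfy \eqref{eq:h} and let $t'>0$. By Lemma \ref{lem:pt}, the functions $f^N$ are uniformly bounded and rapidly decreasing on $[t',T]$. Since $d>2k+1$, the coefficients $\A$, $\bm b$ and $\nabla\cdot\bm b$ are uniformly bounded and Lipschitz in $v$ there. They also inherit any further regularity of $f^N$. The ellipticity degenerates only polynomially as $|v|\to\infty$. Iterating the interior Schauder estimates therefore bounds all the Schwartz seminorms of $f^N(t)$, uniformly in $N$ and locally uniformly in $t\in(0,T]$. The equation then bounds the time derivatives.

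On compact sets away from $v=0$, the equation is uniformly parabolic down to $t=0$ and the data are uniformly Lipschitz. So the $f^N$ are equicontinuous there, up to $t=0$.

We can thus extract a subsequence of even $N$ and a subsequence of odd $N$, both converging locally uniformly on $([0,T]\times\R^d)\setminus\{(0,0)\}$. Call the limits $f^{\rm even}$ and $f^{\rm odd}$, and let $f$ be either one. It is continuous on this set, and
$$f(0)=f_{\rm in}:=h+\sum_{i\le0}G_i,\qquad0\le f^N,\ f\le C_m|v|^{\beta-d}\langle v\rangle^{-m}.$$
By \eqref{eq:p} and dominated convergence, $f^N(t)\to f(t)$ in $L^1_2\cap L^p$ for each $t$. For the same reason property (1) holds, and $t\mapsto H(f(t))$ is continuous on $[0,T]$.

\smallskip\noindent
\emph{Step 2: the equation.} Since $\e\to0$, the limit $f$ is a smooth solution for $t>0$ of the equation in \eqref{eq:app} with $\e=0$. It is positive by the strong maximum principle. This is property (2). The conservation laws pass to the limit.

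By Fatou's lemma, \eqref{eq:P} gives $P_m\le Ct^{(\beta-m)/\nu}$ for $f$. The case $m=2k$ is property (4). The cases $m=2k-2$ and $m=2k-1$ show that the collision terms in the weak formulation are absolutely integrable up to $t=0$. So the weak formulation, which holds on $[s,t]$ for $s>0$, also holds on $[0,t]$.

For $\iota>0$ and $0<s<t$, integration by parts gives
$$
\Big[\int\big((f+\iota)\log(f+\iota)-\iota\log\iota\big)\Big]_s^t=-\int_s^t\!\!\int\frac{\A\nabla f\cdot\nabla f-f\,\bm b\cdot\nabla f}{f+\iota}.
$$
Let $\iota\to0$, using monotone convergence for the term with $\A$ and dominated convergence for the others. The right-hand side tends to $-\frac1{2(d-1)}\int_s^tD(f)$. Then let $s\to0$ and undo the change of time. We obtain property (3). Thus $f$ is a weak solution of \eqref{eq:L}.

\smallskip\noindent
\emph{Step 3: the solutions differ.} The inequalities \eqref{eq:obs} pass to the limit. In the time variable of \eqref{eq:app}, they give
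$$\big\|f^{\rm even}(\tau\lambda^{n-1})-f^{\rm odd}(\tau\lambda^{n-1})\big\|_{L^1}\ge\tfrac12\mu^n\qquad\text{for every }n\le-2.$$

\noindent
\emph{Step 4: an arbitrary background.} Let $h_0\ge0$ be a Schwartz function. For an integer $j\ge0$, put $h(v)=\mu^jq^{-jd}h_0(q^{-j}v)$. Then
$$\sup_c\int h\,|v-c|^{-m}\dd v=q^{j(\beta-m)}\sup_c\int h_0\,|v-c|^{-m}\dd v.$$
Since $\beta<2k-2$, the function $h$ satisfies \eqref{eq:h} for all large $j$. Apply Steps 1--3 to this $h$, and then the scaling \eqref{eq:scal} with $n=j$. We obtain two solutions with all the stated properties and with the datum
$$f_{\rm in}=h_0+\sum_{i\le-j}G_i.$$
For $i\le0$ we have $\|G_i\|_{L^1_2}\le C\mu^i$ and $\|G_i\|_{L^p}=Cq^{i(\beta-d+d/p)}$. By \eqref{eq:p}, this datum tends to $h_0$ in $L^1_2\cap L^p$ as $j\to\infty$. \qed

\appendix

\section{Known results about parabolic equations}\label{app:par}

\emph{Degenerate equations.} Consider a linear parabolic equation whose diffusion matrix is nonnegative, and whose coefficients are continuous and bounded together with all their derivatives in $v$. Bounded classical solutions obey the maximum principle. The Cauchy problem is uniquely solvable among functions which are bounded with all their derivatives in $v$. The bounds depend only on the length of the time interval and on the bounds of the datum and the coefficients. See \cite[Sections 3.1 and 3.2]{SV}. Applying this to $\langle v\rangle^mf$ shows that the Schwartz class is preserved.

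For $\e>0$, the kernels $\alpha a_0$ and $\alpha z$ are bounded with all their derivatives. Take a nonnegative $g\in C([0,1];L^1)$ with the same mass as the datum. Form $\A$ and $\bm b$ from $g$, and solve the linear equation \eqref{eq:app}. The solution is nonnegative and has the same mass. It is bounded in $C^1([0,1];\mathcal S)$ independently of $g$. This defines a continuous compact map of a closed convex subset of $C([0,1];L^1)$ into itself. Schauder's fixed point theorem gives a solution of the nonlinear problem \eqref{eq:app}.

\smallskip
\emph{Uniformly parabolic equations.} Let $u\ge0$ be a classical solution of $\partial_tu=\nabla\cdot(\A\nabla u-\bm bu)$ in $\big((t_1-1,t_1]\cap[0,\infty)\big)\times B(0,1)$. Assume that $\Lambda^{-1}\mathrm{Id}\le\A\le\Lambda\,\mathrm{Id}$ and $|\bm b|\le\Lambda$. The De Giorgi--Moser iteration gives, with $C=C(d)$,
\begin{equation}\label{eq:moser}
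u(t_1,0)\le C\Lambda^C\Big(\sup_t\int_{B(0,1)}u(t)+\mathbf 1_{\{t_1<1\}}\sup_{B(0,1)}u(0,\cdot)\Big).
\end{equation}
Bounded solutions satisfy local H\"older estimates, which hold up to $t=0$ for H\"older data. See \cite{AS} and \cite[Chapter III]{LSU}. We also use the interior Schauder estimates for coefficients which are bounded in $t$ and H\"older in $v$ \cite{Br}. Their constants grow at most polynomially in $\Lambda$ and in the H\"older norms of the coefficients.

\section{Elements of Gaussian measures}

\begin{lem}\label{lem:gauss}
Let $V$ be Gaussian in $\R^d$ with mean $x$ and covariance $\theta d^{-1}\mathrm{Id}$. Then $\Var u(V)\le\theta d^{-1}\,\E|\nabla u(V)|^2$ for Lipschitz $u$. If $m>0$ and $d\ge2m+4$, then for every $c\in\R^d$,
$$\E|V-c|^{-m}\le\min\big((2/\theta)^{m/2},\,|x-c|^{-m}\big).$$
\end{lem}

\begin{proof}
The first assertion is the Gaussian Poincar\'e inequality \cite{BGL}. For the second, consider the mean of $|v-c|^{-m}$ over the sphere $|v-x|=r$. It is symmetric in $r$ and $|x-c|$. Since $|v|^{-m}$ is superharmonic, it is at most $\max(r,|x-c|)^{-m}$. It remains to bound $\E|V-x|^{-m}$. For $j=\lceil m/2\rceil$,
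$$\E|V-x|^{-2j}=\frac{(d/\theta)^j}{(d-2)(d-4)\cdots(d-2j)}\le(2/\theta)^j,$$
and Jensen's inequality concludes the proof.
\end{proof}

\end{document}
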